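\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\def\R{\mathbb{R}}
\def\d{\mathrm{d}}
\def\P{\mathcal{P}}
\def\G{\mathcal{G}}
\DeclareMathOperator{\rank}{rank}

\title[Almost sure global existence]{Almost sure global existence for any number of bodies with homogeneous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $N$-body problem with a homogeneous potential of degree $-p$, $0<p<2$, and ask whether almost every solution exists for all time. For every $N$ and all masses we prove this in two regimes. In the plane and in space it holds up to an explicit exponent, equal to $6/(4N-11)$ and $10/(6N-19)$, respectively, when $N\ge5$. Below this exponent almost every solution also obeys a polynomial growth bound. In dimension $d\ge 2N-4$ it holds for all $p$, including the Newtonian case $p=1$.

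The second result follows from an extension of the three-body theorems of Painlev\'e and Sundman. If the angular momentum has rank at least $2N-4$, then a solution grows at most linearly and can only end in a single binary collision. In particular, almost every Newtonian solution in these dimensions has limiting velocities. The Newtonian problem in $\R^2$ and $\R^3$ with $N\ge5$ is not settled here.
\end{abstract}

\maketitle

\section*{Declaration of AI use}
The results, proofs and text of this paper were produced by an AI system. Ideas taken from earlier work are credited where they are used.

\section{Introduction}

Fix a dimension $d\ge2$, masses $m_1,\dots,m_N>0$ with $N\ge3$, and an exponent $p\in(0,2)$. We are concerned with the system
\begin{equation}\label{eq N-body}
m_i\ddot x_i=-\sum_{j\ne i}\frac{m_im_j(x_i-x_j)}{r_{ij}^{p+2}},\qquad r_{ij}=|x_i-x_j|,\quad x_i\in\R^d .
\end{equation}
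By Galilean invariance we may keep the center of mass at the origin. Let $\P$ be the resulting phase space, with collision configurations removed, and write $|x|^2=\sum m_i|x_i|^2$. The local flow $\Phi_t$ preserves the Lebesgue measure on $\P$, as well as the energy and the angular momentum
\[
H=\frac12\sum_i m_i|\dot x_i|^2-\frac1p\sum_{i<j}\frac{m_im_j}{r_{ij}^p},
\qquad
J=\sum_i m_i\,x_i\wedge\dot x_i\in\Lambda^2\R^d .
\]
For $z\in\P$, let $[0,t^+(z))$ be the maximal forward interval of existence. The \emph{energy of the pair} $\{i,j\}$ is
\[
h_{ij}=\frac{m_im_j}{2(m_i+m_j)}|\dot x_i-\dot x_j|^2-\frac{m_im_j}{p\,r_{ij}^p}.
\]

Much is known about solutions that exist for all positive time and grow at most linearly. For $p=1$, Marchal--Saari \cite{MS} proved that they have the form $vt+O(t^{2/3})$. Expansive solutions with prescribed profiles were constructed by Maderna--Venturelli \cite{MV} and Polimeni--Terracini \cite{PT}. Wu \cite{Wu} recently obtained convergent expansions for such solutions with general $p$.

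Not every solution is of this kind. Besides collisions, there are \emph{noncollision singularities}, in which the system becomes unbounded in finite time. They were constructed for $p=1$ by Xia \cite{Xia}, Gerver \cite{Gerver} and Xue \cite{Xue}. Whether the asymptotic theory concerns typical motions thus depends on a more basic question, which opens Simon's list of problems \cite{Simon}:
\begin{center}
\emph{Do the initial data with $t^+<\infty$ form a set of measure zero?}
\end{center}
We give two positive answers, each valid for an arbitrary number of bodies.

\subsection{The plane and the space} \

For $d\in\{2,3\}$ and $N\ge4$, set
\begin{equation}\label{eq exponents}
a=\begin{cases}2N-7,& d=2,\\ \max\{1,3N-12\},& d=3,\end{cases}
\qquad
\gamma=(2d-1)\Big(\frac2p-1\Big)-2a .
\end{equation}
The condition $\gamma\ge0$ is equivalent to $p\le p_*$, where
\[
p_*=\frac{6}{4N-11}\quad(d=2),\qquad
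p_*=\min\Big\{\frac{10}{7},\frac{10}{6N-19}\Big\}\quad(d=3).
\]

\begin{thm}[Almost sure global existence]\label{thm low} \

Let $d\in\{2,3\}$, $N\ge4$ and $0<p\le p_*$. For any positive masses, the initial data whose solution is not defined on all of $\R$ form a set of measure zero and of first Baire category.

If $p<p_*$ and $\beta>(a+1)/\gamma$, then almost every solution satisfies
\begin{equation}\label{eq growth}
|x(t)|=O(t^{1+\beta}),\qquad \min_{i<j}h_{ij}(t)\ge -O(t^{2\beta})\qquad\text{as }t\to+\infty .
\end{equation}
\end{thm}

\begin{rmk}
In space, $p_*$ equals $10/7$, $10/11$ and $10/17$ for $N=4,5,6$. Thus Theorem~\ref{thm low} contains the Newtonian case only for $N=4$. For fixed $N$, the lower bound on $\beta$ tends to $0$ with $p$. Dimensions $d\ge4$ are discussed in Remark~\ref{rmk higher d}.
\end{rmk}

Collisions form a null set for every $N$. This is due to Saari \cite{Saari71}, and was extended to general potentials by Fleischer--Knauf \cite{FK2} and Duignan--Quaschner \cite{DQ}. For noncollision singularities, Saari \cite{Saari77} settled the Newtonian four-body problem. Knauf \cite{Knauf} added the almost sure existence of limiting velocities for four bodies in dimension $d\ge3$. Quaschner \cite{Quaschner} allows any $N$, but treats the singularities whose singular subsystems have at most four bodies. Theorem~\ref{thm low} makes no assumption on the singularity. We know of no earlier published result of this kind for $N\ge5$ and an attractive power law.

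As in \cite{Saari71,FK1}, we estimate the Liouville flux that a singular orbit must contribute to. The point is to do so without describing the singular orbits. Large speeds require a tightly bound pair, and the energy of such a pair changes only through tidal forces. After one correction of this energy, the flux is concentrated at triple encounters. Their small phase volume compensates for the large volume available to the other $N-3$ bodies.

\subsection{Angular momentum of high rank} \

The second result concerns individual solutions. The rank of $J$ is its rank as a skew-symmetric matrix. It is an even number, at most $\min\{d,2N-2\}$.

\begin{thm}[Regularity at high rank]\label{thm rank} \

Let $d\ge2$, $N\ge3$ and $0<p<2$. Let $x$ be a solution of \eqref{eq N-body} on its maximal interval $[0,t^+)$, and suppose that $\rank J\ge 2N-4$. Then there is $C>0$ such that, for all $t\in[0,t^+)$:
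\begin{enumerate}
\item all mutual distances, except possibly the smallest one, are at least $1/C$;
\item $h_{ij}(t)\ge -C$ for all $i<j$;
\item $|x(t)|\le C(1+t)$.
\end{enumerate}
If $t^+<\infty$, then all positions converge as $t\to t^+$, and exactly two of the limits coincide.
\end{thm}

\begin{cor}[Typical solutions in high dimension]\label{cor high} \

Let $N\ge3$, $d\ge 2N-4$ and $0<p<2$. For any positive masses, almost every solution is defined on $\R$ and grows at most linearly. The data with a singular solution form a set of first Baire category. If $p=1$, then almost every solution satisfies
\[
x(t)=vt+O(t^{2/3})\qquad\text{as }t\to+\infty
\]
for some $v\in\R^{dN}$ depending on the solution.
\end{cor}

For $N=3$ the hypothesis of Theorem~\ref{thm rank} reads $J\ne0$. Its last assertion then combines Painlev\'e's theorem that three bodies have only collision singularities with Sundman's exclusion of triple collisions \cite{Sundman}. The role of the rank of $J$ in higher dimensions was brought out by Albouy--Chenciner \cite{AC}, and three bodies with $\rank J=4$ were studied by Albouy--Dullin \cite{AD}. Some rank hypothesis is necessary: for $N=4$ we require rank at least $4$, while the planar singularities of \cite{Xue} have rank at most $2$.

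\medskip
Section~\ref{sec pre} contains the estimates shared by the two parts. Theorem~\ref{thm low} is proved in Section~\ref{sec low}. Theorem~\ref{thm rank} and Corollary~\ref{cor high} are proved in Section~\ref{sec rank}.

\medskip\noindent
\textbf{Notations.} The Lebesgue measure of a set $S$ is $|S|$. For $E\ge1$ we put $\P_E=\{z\in\P:|H|\le E,\ |J|\le E\}$, an invariant set. In Sections~\ref{sec pre} and~\ref{sec low}, the positive constants $c,C$ depend only on $d,N,p,E$ and the masses, unless we say otherwise.

\section{Preliminaries}\label{sec pre}

We recall two standard facts. The function $t^+$ is lower semicontinuous. If $t^+<\infty$, then $\min r_{ij}(t)\to0$ as $t\to t^+$. Indeed, a lower bound for the distances at one time bounds the speeds through $H$, and so gives a definite further time of existence.

We also use Jacobi coordinates. Starting from the single bodies, merge two groups at a time until one group is left. The merger of groups with masses $M,M'$ and centers $c,c'$ defines the \emph{Jacobi pair}
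\[
y=c-c',\qquad q=\mu\dot y,\qquad \mu=\frac{MM'}{M+M'} .
\]
The $N-1$ pairs $(y_l,q_l)$ are linear coordinates on $\P$, and
\begin{equation}\label{eq Jacobi}
\begin{gathered}
|x|^2=\sum_l\mu_l|y_l|^2,\qquad \sum_i m_i|\dot x_i|^2=\sum_l\frac{|q_l|^2}{\mu_l},\\
\sum_i m_ix_i\cdot\dot x_i=\sum_l y_l\cdot q_l,\qquad J=\sum_l y_l\wedge q_l .
\end{gathered}
\end{equation}

The first lemma is an integrated form of the Poincar\'e surface method of \cite{FK1}.

\begin{lem}\label{lem crossing}
Let $w\ge0$ be a measurable function on $\P$, and let $T>0$. Then
\[
\Big|\Big\{z:\int_0^{\min\{T,t^+(z)\}}w(\Phi_tz)\,\d t\ge1\Big\}\Big|\le T\int_\P w\,\d z .
\]
\end{lem}

\begin{proof}
The map $\Phi_t$ is injective and measure preserving on $\{t^+>t\}$. Hence $\int_{\{t^+>t\}}w(\Phi_tz)\,\d z\le\int_\P w\,\d z$. Integrate over $t\in[0,T]$ and apply Fubini's theorem and Markov's inequality.
\end{proof}

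Given a speed $u\ge1$, we introduce the corresponding length and action
\[
\delta=u^{-2/p},\qquad L=\delta u=u^{1-2/p}\le1 .
\]
The \emph{size} of a triple $\tau=\{i,j,k\}$ is $\rho_\tau=(r_{ij}^2+r_{jk}^2+r_{ki}^2)^{1/2}$. A pair $\{i,j\}$ is called \emph{close} if $r_{ij}\le\delta/4$.

Suppose that $\{i,j\}$ is close and $\rho_{\{i,j,k\}}\ge\delta$. Then
\begin{equation}\label{eq isolated}
r_{ik}>\delta/2\quad\text{and}\quad r_{jk}>\delta/2,
\end{equation}
because otherwise $\rho_{\{i,j,k\}}^2\le(\frac1{16}+\frac14+\frac9{16})\delta^2<\delta^2$. In particular, close pairs are disjoint when all triples have size at least $\delta$.

The next lemma is the usual first step of averaging for a tight binary.

\begin{lem}[Corrected pair energy]\label{lem tidal}
For each pair $\{i,j\}$ there is a function $W_{ij}$ of the positions with the following property. Whenever $\{i,j\}$ is close and all triples have size at least $\delta$, we have $|W_{ij}|\le A_0u^2$ and
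\begin{equation}\label{eq tidal}
\Big|\frac{\d}{\d t}(h_{ij}-W_{ij})\Big|\le Cu^2\,\frac s\delta\sum_{\tau\supset\{i,j\}}\Big(\frac{\delta}{\rho_\tau}\Big)^{p+3},
\qquad s:=\max_l|\dot x_l| .
\end{equation}
The constants $A_0$ and $C$ do not depend on $E$.
\end{lem}

\begin{proof}
Let $M=m_i+m_j$, $\mu=m_im_j/M$ and $y=x_i-x_j$. Let $\xi_k$ be the vector from $x_k$ to the center of mass of the pair. With $\varphi(\xi)=|\xi|^{-p}/p$, define
\[
W_k(y,\xi)=m_k\Big[m_i\varphi\Big(\xi+\frac{m_j}{M}y\Big)+m_j\varphi\Big(\xi-\frac{m_i}{M}y\Big)-M\varphi(\xi)\Big]
\]
and $W_{ij}=\sum_{k\ne i,j}W_k(y,\xi_k)$. By \eqref{eq N-body},
\[
\mu\ddot y=m_im_j\nabla\varphi(y)+\sum_{k\neq i,j}\nabla_yW_k(y,\xi_k).
\]
Therefore
\[
\frac{\d}{\d t}(h_{ij}-W_{ij})=-\sum_{k\neq i,j}\nabla_\xi W_k(y,\xi_k)\cdot\dot\xi_k .
\]

By \eqref{eq isolated}, every point of the segment $[x_i,x_j]$ has distance at least $\delta/4$ from $x_k$. This distance is also at least $|\xi_k|-\delta/4$, hence at least $|\xi_k|/2$. It follows as well that $|\xi_k|\ge c\rho_{\{i,j,k\}}$. The terms of order zero and one in $y$ cancel in $W_k$, so Taylor's formula gives
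\[
|W_k|\le C\delta^2|\xi_k|^{-p-2},\qquad |\nabla_\xi W_k|\le C\delta^2|\xi_k|^{-p-3}.
\]
Both claims follow from $\delta^{-p}=u^2$ and $|\dot\xi_k|\le2s$.
\end{proof}

Fix $A\ge8A_0$, independent of $u$, so large that $h_{ij}\le-Au^2/2$ forces $\{i,j\}$ to be close. This is possible because $h_{ij}\ge-m_im_j/(p\,r_{ij}^p)$.

\begin{defn}[Regular region and its core]
We set
\begin{align*}
\G(u)&=\{z\in\P_E:\ \rho_\tau\ge\delta\text{ for all }\tau,\ \ h_{ij}\ge-Au^2\text{ for all }i<j\},\\
\G_0(u)&=\{z\in\P_E:\ \rho_\tau\ge2\delta\text{ for all }\tau,\ \ h_{ij}\ge-Au^2/2\text{ for all }i<j\}.
\end{align*}
\end{defn}

Both families increase with $u$ and exhaust $\P_E$. At a point of $\G(u)$, we call a system of Jacobi coordinates \emph{adapted} if its first mergers join the close pairs.

\begin{lem}\label{lem structure}
At a point of $\G(u)$, in any adapted system,
\begin{equation}\label{eq momenta}
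|q_l|\le C|y_l|^{-p/2}\ \text{ for the close pairs},\qquad |q_l|\le Cu\ \text{ for the other }l .
\end{equation}
If a solution stays in $\G(u)$ on $[0,t]$, then
\begin{equation}\label{eq position}
|x(t)|\le1+|x(0)|+Cut .
\end{equation}
\end{lem}

\begin{proof}
The pairs that are not close contribute at most $C\delta^{-p}=Cu^2$ to the potential. By \eqref{eq Jacobi},
\[
\sum_{\{i,j\}\text{ close}}(h_{ij}+Au^2)+\sum_{\text{other }l}\frac{|q_l|^2}{2\mu_l}\le H+Cu^2\le Cu^2 .
\]
All terms on the left are nonnegative, so each is at most $Cu^2$. For a close pair we also have $u^2\le r_{ij}^{-p}$. This gives \eqref{eq momenta}.

A close pair satisfies $|y_l||q_l|\le C|y_l|^{1-p/2}\le C$. Hence \eqref{eq Jacobi} yields $\frac{\d}{\d t}|x|^2\le Cu|x|+C$. Thus $\frac{\d}{\d t}(1+|x|^2)^{1/2}\le Cu$, which implies \eqref{eq position}.
\end{proof}

In volume estimates we will use the energy through the following fact. Since $d\ge2$, polar coordinates give, for all $b>0$ and $e\in\R$,
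\begin{equation}\label{eq shell}
\Big|\Big\{q\in\R^d:\ |q|\le b,\ \Big|\frac{|q|^2}{2\mu}-e\Big|\le E\Big\}\Big|\le Cb^{d-2}.
\end{equation}

The last lemma is a special case of the improbability of collisions \cite{Saari71,FK2,DQ}. We include its short proof.

\begin{lem}\label{lem binary}
For each $u\ge1$, the set of $z$ such that $t^+(z)<\infty$ and $\Phi_tz\in\G(u)$ for all $t\in[0,t^+(z))$ has measure zero.
\end{lem}

\begin{proof}
It suffices to consider data with $t^+\le T$, $|x(0)|\le R_0$ and $\min r_{ij}(0)>2\eta_0$, where $0<\eta_0<\delta/8$. In this proof the constants may depend on $u,T,R_0$. By \eqref{eq position}, these solutions satisfy $|x|\le C$.

Let $\eta<\eta_0$. Along each of these solutions, some $r_{ij}$ crosses the interval $[\eta,2\eta]$. During the crossing, $|\dot r_{ij}|\le C\eta^{-p/2}$ by \eqref{eq momenta}. By Lemma~\ref{lem crossing}, the measure of our set is at most
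\[
C\eta^{-1-p/2}\sum_{i<j}\big|\G(u)\cap\{|x|\le C,\ r_{ij}\in[\eta,2\eta]\}\big| .
\]

Split each set in this sum according to its family of close pairs, and use adapted coordinates. By \eqref{eq shell}, the Jacobi pair of $\{i,j\}$ contributes at most $C\eta^{d}\eta^{-p(d-2)/2}$. Every other Jacobi pair ranges over a set of finite volume, by \eqref{eq momenta} and $p<2$. The bound is therefore $C\eta^{(d-1)(1-p/2)}$, which tends to $0$ with $\eta$.
\end{proof}

\section{Global existence in the plane and in space}\label{sec low}

Throughout this section $d\in\{2,3\}$, $N\ge4$ and $0<p\le p_*$. Since $p_*\le6/5$ in the plane and $p_*\le10/7$ in space, we have
\begin{equation}\label{eq integrable}
p(d+1)<2d .
\end{equation}
Theorem~\ref{thm low} will follow from a tail bound for leaving the regular region.

\begin{prop}\label{prop tail}
Let $u\ge1$ and $T,R_0>0$. Consider the points $z\in\G_0(u)$ with $|x(0)|\le R_0$ whose solution leaves $\G(u)$ at some time $t\le T$ with $t<t^+(z)$. They are contained in a set of measure at most
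\[
C\,T\Big(T+\frac{1+R_0}{u}\Big)^{a}u^{-\gamma}.
\]
\end{prop}

We put $R=1+R_0+CuT$, with $C$ as in \eqref{eq position}, and prove the proposition in three steps.

\medskip\noindent
\textbf{Step 1: a weight that every exit must cross.}

Let $\chi_\tau=1$ if $\rho_\tau\le2\delta$ or if $\tau$ contains a close pair, and let $\chi_\tau=0$ otherwise. With $s=\max_l|\dot x_l|$, define
\begin{equation}\label{eq weight}
w=\frac s\delta\sum_\tau\chi_\tau\Big(\frac{\delta}{\rho_\tau}\Big)^{p+3}
\quad\text{on }\G(u)\cap\{|x|\le R\},
\end{equation}
and $w=0$ elsewhere.

\begin{lem}\label{lem exit}
Every solution considered in Proposition~\ref{prop tail} satisfies
\[
\int_0^{\min\{T,t^+\}}w(\Phi_tz)\,\d t\ge c .
\]
\end{lem}

\begin{proof}
Let $t_1\le T$ be the infimum of the times at which the solution is outside $\G(u)$. On $[0,t_1]$ it lies in $\G(u)$, and $|x|\le R$ by \eqref{eq position}. Since $H$ and $J$ are conserved, at time $t_1$ either $\rho_\tau=\delta$ for some triple or $h_{ij}=-Au^2$ for some pair.

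In the first case, let $t_0<t_1$ be the last time at which $\rho_\tau=2\delta$. On $[t_0,t_1]$ we have $\delta\le\rho_\tau\le2\delta$, and so $|\dot\rho_\tau|\le Cs\le C\delta w$. Integration gives the claim.

In the second case, let $t_0<t_1$ be the last time at which $h_{ij}=-Au^2/2$. By the choice of $A$, the pair is close on $[t_0,t_1]$. By Lemma~\ref{lem tidal}, $h_{ij}-W_{ij}$ changes on this interval by at least
\[
Au^2/2-2A_0u^2\ge Au^2/4,
\]
while its derivative is bounded in absolute value by $Cu^2w$. Again the claim follows.
\end{proof}

\noindent
\textbf{Step 2: the phase volume of a triple encounter.}

We first account for the angular momentum. For $n\ge1$, let $a_n=2n-1$ if $d=2$ and $a_n=\max\{1,3n-3\}$ if $d=3$. Put $a_0=0$. This sequence is nondecreasing, and $a=a_{N-3}$.

\begin{lem}\label{lem angular}
Let $n\ge1$, $b>0$ and $J_0\in\Lambda^2\R^d$. The set of $(y_l,q_l)_{l=1}^n\in\R^{2dn}$ with
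\[
|y_l|\le R,\qquad |q_l|\le u,\qquad \Big|\sum_{l=1}^n y_l\wedge q_l-J_0\Big|\le b
\]
has measure at most $C(Ru)^{a_n}$, where $C$ depends only on $n$ and $b$.
\end{lem}

\begin{proof}
Let $\Lambda$ be a linear map of rank $k$ on $\R^m$, and let $\Delta$ be the product of its nonzero singular values. For any $J_1$, the set $\{|y|\le R,\ |\Lambda y-J_1|\le b\}$ has measure at most $CR^{m-k}b^k/\Delta$. We apply this with the momenta fixed.

If $d=2$, the map $y_1\mapsto y_1\wedge q_1$ has $k=1$ and $\Delta=|q_1|$. The pair $(y_1,q_1)$ then contributes at most $CR\int_{|q_1|\le u}|q_1|^{-1}\d q_1\le CRu$. Each other pair contributes at most $C(Ru)^2$.

If $d=3$ and $n=1$, the same map has $k=2$ and $\Delta=|q_1|^2$. The measure is at most $CR\int_{|q_1|\le u}|q_1|^{-2}\d q_1\le CRu$.

If $d=3$ and $n\ge2$, we use $\Lambda(y_1,y_2)=y_1\wedge q_1+y_2\wedge q_2$ and identify $\Lambda^2\R^3$ with $\R^3$. Let $s_1,s_2,0$ be the eigenvalues of $S=q_1q_1^T+q_2q_2^T$. Then $\Lambda\Lambda^T=(\operatorname{tr}S)I-S$ has the eigenvalues $s_2,s_1,s_1+s_2$. For almost all $(q_1,q_2)$ we thus have $k=3$ and
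\[
\Delta=|q_1\wedge q_2|\,\big(|q_1|^2+|q_2|^2\big)^{1/2}.
\]
The function $1/\Delta$ is locally integrable on $\R^6$ and homogeneous of degree $-3$. The first two pairs therefore contribute at most $C(Ru)^3$. Each other pair contributes at most $C(Ru)^3$ as well.
\end{proof}

\begin{lem}\label{lem volume}
For a triple $\tau$ and $D\ge\delta$, let
\[
\Omega=\G(u)\cap\{|x|\le R,\ \chi_\tau=1,\ \rho_\tau\le D\}.
\]
Then
\[
\int_\Omega s\,\d z\le C\,u^{-1}L^d(Du)^d(Ru)^a .
\]
\end{lem}

\begin{proof}
Split $\Omega$ into finitely many parts according to the family of close pairs, and fix one part. We refer to the close pairs and to the remaining single bodies as \emph{blocks}. We choose an adapted Jacobi system and single out two of its pairs.
\begin{itemize}
\item Suppose that $\tau$ contains a close pair. Let $(y_1,q_1)$ belong to this pair. Let $(y_2,q_2)$ belong to its merger with the block that contains the third body of $\tau$.
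\item Suppose that $\tau$ contains no close pair. Then $\rho_\tau\le2\delta$, and the bodies of $\tau$ lie in three different blocks, whose centers are within $C\delta$ of each other. Let $(y_1,q_1)$ and $(y_2,q_2)$ belong to the two mergers that join these blocks.
\end{itemize}

Call $(y_1,q_1)$ and the Jacobi pairs of all close pairs \emph{tight}. Call the remaining pairs, other than $(y_2,q_2)$, \emph{long}. There are $n\le N-3$ long pairs. By \eqref{eq momenta}, there is a constant $C_1$ such that in both cases
\begin{equation}\label{eq box}
\begin{aligned}
|y_l|&\le C_1\delta, & |q_l|&\le C|y_l|^{-p/2} &&\text{for tight pairs},\\
|y_2|&\le CD, & |q_2|&\le Cu,\\
|y_l|&\le CR, & |q_l|&\le Cu &&\text{for long pairs}.
\end{aligned}
\end{equation}
In the second case, the bound on $q_1$ follows from $|q_1|\le Cu=C\delta^{-p/2}$. From \eqref{eq box} we get
\begin{equation}\label{eq speed}
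s\le C\max_l|q_l|\le Cu\prod_{l\text{ tight}}\Big(\frac{C_1\delta}{|y_l|}\Big)^{p/2},
\end{equation}
since every factor in the product is at least $1$. Each tight pair satisfies $|y_l\wedge q_l|\le C$. Hence $|J|\le E$ implies
\begin{equation}\label{eq relaxed J}
\Big|y_2\wedge q_2+\sum_{l\text{ long}}y_l\wedge q_l\Big|\le C .
\end{equation}

We integrate the right side of \eqref{eq speed} over the larger set defined by \eqref{eq box}, \eqref{eq relaxed J} and $|H|\le E$.

We begin with $q_1$. It does not appear in \eqref{eq relaxed J}, and it enters $H$ only through $|q_1|^2/2\mu_1$. By \eqref{eq shell}, the $q_1$-integral is at most $C|y_1|^{-p(d-2)/2}$, whatever the values of the other variables. The first pair therefore contributes at most
\[
C\int_{|y|\le C_1\delta}\Big(\frac{\delta}{|y|}\Big)^{p/2}|y|^{-p(d-2)/2}\,\d y\le C\delta^du^{d-2}=CL^du^{-2}.
\]
By \eqref{eq integrable}, every other tight pair contributes at most
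\[
C\int_{|y|\le C_1\delta}\Big(\frac{\delta}{|y|}\Big)^{p/2}|y|^{-pd/2}\,\d y\le CL^d\le C .
\]
For fixed $(y_2,q_2)$, Lemma~\ref{lem angular} bounds the volume of the long pairs by $C(Ru)^{a_n}\le C(Ru)^a$. Here we used $Ru\ge1$. Finally, $(y_2,q_2)$ contributes at most $C(Du)^d$. Multiplying these bounds with the factor $u$ in \eqref{eq speed} proves the lemma.
\end{proof}

\noindent
\textbf{Step 3: summation over the size of the triple.}

\begin{proof}[Proof of Proposition~\ref{prop tail}]
Decompose each term of \eqref{eq weight} into the regions $2^{k-1}\delta\le\rho_\tau\le2^k\delta$, $k\ge1$. Lemma~\ref{lem volume} with $D=2^k\delta$ gives
\begin{equation}\label{eq dyadic}
\int_\P w\,\d z\le\frac{C}{\delta u}\,L^{2d}(Ru)^a\sum_{k\ge1}2^{k(d-3-p)}\le CL^{2d-1}(Ru)^a .
\end{equation}
The series converges because $d\le3$. By \eqref{eq exponents},
\[
L^{2d-1}(Ru)^a=(R/u)^au^{-\gamma}.
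\]
The proposition now follows from Lemmas~\ref{lem crossing} and~\ref{lem exit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm low}]
Fix $E$ and let $S(T)=\{z\in\P_E:t^+(z)\le T\}$. By Lemma~\ref{lem binary}, for almost every point of $S(T)$ the solution leaves $\G(u)$ before $t^+$. Proposition~\ref{prop tail} and $\gamma\ge0$ give
\[
\big|S(T)\cap\G_0(u)\cap\{|x|\le R_0\}\big|\le CT\Big(T+\frac{1+R_0}{u}\Big)^a .
\]
Let $u\to\infty$, and then $R_0\to\infty$. We obtain
\begin{equation}\label{eq short time}
|S(T)|\le CT^{1+a}\qquad\text{for every }T>0 .
\end{equation}

Now divide $[0,T]$ into $k$ equal intervals. For $0\le j<k$, the map $\Phi_{jT/k}$ sends the set
\[
\{z\in\P_E:\ jT/k<t^+(z)\le(j+1)T/k\}
\]
injectively into $S(T/k)$ and preserves measure. By \eqref{eq short time},
\[
|S(T)|\le Ck\,(T/k)^{1+a}.
\]
Since $a\ge1$, letting $k\to\infty$ shows that $|S(T)|=0$.

As $E$ is arbitrary, each set $\{t^+\le T\}$ is null. It is also closed, hence nowhere dense. Taking the union over $T\in\mathbb N$ and using time reversal proves the first assertion.

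Suppose next that $\gamma>0$ and $\beta>(a+1)/\gamma$. Fix $R_0$, and apply Proposition~\ref{prop tail} with $T_k=2^k$ and $u_k=T_k^\beta$. The resulting bounds are $O(T_k^{1+a-\beta\gamma})$, so they are summable in $k$. Every point of $\P_E$ lies in $\G_0(u_k)$ for large $k$. By the Borel--Cantelli lemma, almost every solution in $\P_E$ with $|x(0)|\le R_0$ stays in $\G(u_k)$ on $[0,T_k]$ for all large $k$. The definition of $\G(u_k)$ and \eqref{eq position} then give \eqref{eq growth}.
\end{proof}

\begin{rmk}\label{rmk higher d}
The argument also gives a range of exponents in every dimension $d\ge4$. Dropping \eqref{eq relaxed J}, we obtain Lemma~\ref{lem volume} with $a=d(N-3)$. In \eqref{eq dyadic} only the terms with $2^k\delta\le CR$ occur, so the sum is at most $C(R/\delta)^{d-3}$. For fixed $T$ and $R_0$, the tail bound becomes $O(u^{2dN-3d-4-(2d+4)/p})$. Thus almost every solution is global if $N\ge4$ and
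\[
p<\frac{2d+4}{2dN-3d-4}.
\]
Condition \eqref{eq integrable} holds in this range.
\end{rmk}

\section{Solutions with angular momentum of high rank}\label{sec rank}

We return to arbitrary $d\ge2$, $N\ge3$ and $0<p<2$.

\subsection{Velocity changes without close encounters} \

A tight binary is a source of energy for the other bodies, so their speeds cannot be bounded by energy conservation. The following lemma uses only the balance of momentum, and its bound does not depend on the length of the time interval. The splitting into groups in its proof is in the spirit of \cite{MS}.

\begin{lem}\label{lem velocity}
Let $c_1,\dots,c_n\in C^2([t_0,t_1];\R^d)$ satisfy
\[
M_k\ddot c_k=\sum_{l\ne k}F_{kl}+G_k,\qquad F_{kl}=-F_{lk},\qquad |F_{kl}|\le C_0|c_k-c_l|^{-p-1},
\]
where $M_k>0$. Suppose that for some $\eta>0$ and $g\ge\eta^{-p/2}$,
\[
|c_k-c_l|\ge\eta\quad(k\ne l),\qquad \int_{t_0}^{t_1}|G_k|\,\d t\le g .
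\]
Then $|\dot c_k(t)-\dot c_k(t_0)|\le Cg$ for all $k$ and $t$, where $C$ depends only on $p$, $C_0$ and $M_1,\dots,M_n$.
\end{lem}

\begin{proof}
We use induction on $n$. The case $n=1$ is immediate. Let $n\ge2$, and let $C'$ be a constant that works for all proper subfamilies of the masses. Let $K\ge2n$ be a constant to be fixed below.

The internal forces cancel, so the velocity of the center of mass changes by at most $Cg$. Let $t'$ be the first time at which $\max_{k,l}|\dot c_k-\dot c_l|\ge Kg$, with $t'=t_1$ if there is none. If $t'>t_0$, then on $[t_0,t']$ every velocity is within $Kg$ of that of the center of mass. Hence it changes there by at most $(2K+C)g$. It remains to consider $[t',t_1]$ when $t'<t_1$.

Join $k$ and $l$ by an edge if $|\dot c_k(t')-\dot c_l(t')|<Kg/n$. This graph is disconnected. We can therefore split the particles into two nonempty groups with no edge between them. Let $[t',t'']$ be the maximal interval on which
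\begin{equation}\label{eq bootstrap}
|\dot c_k(t)-\dot c_k(t')|\le\frac{Kg}{4n}\qquad\text{for all }k .
\end{equation}

Take $k$ and $l$ in different groups. Let $\sigma(t)$ be the component of $c_k-c_l$ in the direction of $\dot c_k(t')-\dot c_l(t')$. On $[t',t'']$ we have $\dot\sigma\ge Kg/(2n)\ge g$ and $|c_k-c_l|\ge\max\{\eta,|\sigma|\}$. Therefore
\[
\int_{t'}^{t''}|F_{kl}|\,\d t\le\frac{C_0}{g}\int_\R\frac{\d\sigma}{\max\{\eta,|\sigma|\}^{p+1}}\le\frac{C\eta^{-p}}{g}\le Cg .
\]

Regard the forces between the groups as external. On $[t',t'']$ each group then satisfies the hypotheses of the lemma with $g$ replaced by $C''g$, where $C''\ge1$ does not depend on $K$. By induction, the left side of \eqref{eq bootstrap} is at most $C'C''g$. Choosing $K>4nC'C''$, we conclude by continuity that $t''=t_1$. This completes the induction.
\end{proof}

\subsection{Exclusion of multiple encounters} \

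In this subsection the constants may depend on the solution, but not on time.

\begin{proof}[Proof of Theorem~\ref{thm rank}]
The bivectors of rank at most $2N-6$ form a closed set that does not contain $J$. Let $\kappa>0$ be the distance from $J$ to this set. A sum of $N-3$ terms $y_l\wedge q_l$ has rank at most $2N-6$. By \eqref{eq Jacobi}, any two pairs of any Jacobi system therefore satisfy
\begin{equation}\label{eq two pairs}
|y_1\wedge q_1|+|y_2\wedge q_2|\ge\kappa .
\end{equation}

Let $r(t)=\min_{i<j}r_{ij}(t)$. When $r\le1$, conservation of energy bounds all speeds by $Cr^{-p/2}$. The Jacobi pair $(y_1,q_1)$ of a closest pair of bodies then satisfies $|y_1\wedge q_1|\le Cr^{1-p/2}$. Choose $0<r_0<\min\{1,r(0)\}$ so small that this is at most $\kappa/2$ whenever $r\le r_0$.

At a time with $r\le r_0$, replace a closest pair by its center of mass. This leaves $N-1$ particles $c_1,\dots,c_{N-1}$. Any two of them can be merged in the second step of a Jacobi system. Hence \eqref{eq two pairs} gives
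\begin{equation}\label{eq barrier}
|c_k-c_l|\,|\dot c_k-\dot c_l|\ge c\qquad(k\ne l).
\end{equation}
In particular $|c_k-c_l|\ge cr^{p/2}$. Since $p<2$, after decreasing $r_0$ we have
\begin{equation}\label{eq gap}
|c_k-c_l|\ge4r\qquad\text{whenever }r\le r_0 .
\end{equation}
All other mutual distances are then at least $3r$. So the closest pair is unique, and it does not change on any time interval on which $r\le r_0$.

Let $(t_0,t_1)$ be a component of $\{t\in[0,t^+):r(t)<r_0\}$. Then $r(t_0)=r_0$, so all speeds at time $t_0$ are bounded by a constant that does not depend on the component. For $t'\in(t_0,t_1)$, put
\[
V=1+\max_{t\in[t_0,t']}\max_k|\dot c_k(t)| .
\]
By \eqref{eq barrier}, the particles keep mutual distances at least $\eta=c/V$ on $[t_0,t']$. The total forces between them are antisymmetric. By \eqref{eq gap}, these forces are bounded by $C|c_k-c_l|^{-p-1}$. Lemma~\ref{lem velocity}, with $G_k=0$ and $g=\eta^{-p/2}$, yields
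\[
V\le C+CV^{p/2}.
\]
As $p<2$, it follows that $V\le C$, uniformly in $t'$ and in the component.

Thus, whenever $r<r_0$, the particles have bounded velocities. By \eqref{eq barrier}, their mutual distances are bounded below. Together with \eqref{eq gap}, this proves (1) at these times, and (2) for every pair other than the closest one. The energy of the closest pair differs from $H$ by the kinetic energy of the particles and by the remaining potential terms. Both are bounded, so (2) holds for this pair too. When $r\ge r_0$, (1) and (2) are obvious.

By (1) and (2), the whole solution lies in $\G(u)$ for suitable $E$ and $u$. Then (3) follows from \eqref{eq position}.

Finally, suppose that $t^+<\infty$. Then $r(t)\to0$, so some component has the form $(t_0,t^+)$. On this interval the particles have bounded velocities and stay apart. They therefore converge to distinct points. The distance within the closest pair tends to zero, which proves the last assertion.
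\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor high}]
The condition $\rank J<2N-4$ is algebraic in the Jacobi coordinates. It does not hold identically when $d\ge2N-4$: take $y_l=e_{2l-1}$ and $q_l=e_{2l}$ for $l\le N-2$, and $q_{N-1}=0$, where $e_1,\dots,e_d$ is the standard basis. So $\rank J\ge2N-4$ almost everywhere.

By Theorem~\ref{thm rank}, each solution with this property stays in $\G(u)$ for some integers $E$ and $u$, and grows at most linearly. By Lemma~\ref{lem binary}, almost all of these solutions have $t^+=\infty$. Time reversal gives the same conclusion for negative times. The category statement follows as in the proof of Theorem~\ref{thm low}.

For $p=1$ we apply the theorem of Marchal--Saari \cite{MS}, which holds in any Euclidean space (see also \cite{MV}). It states that a Newtonian solution on $[0,+\infty)$ satisfies either $\max_{i<j}r_{ij}(t)/t\to\infty$, or $x(t)=vt+O(t^{2/3})$ for some $v$. The first alternative is excluded by linear growth.
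\end{proof}

\end{document}
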